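\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathptmx}

\numberwithin{equation}{section}

\renewcommand{\H}{\mathrm{H}}
\renewcommand{\SS}{\mathbb{S}}
\renewcommand{\L}{\mathrm{L}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\A}{\mathrm{A}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\Sip}{\Sigma^\infty_+}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
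\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{\bf The Ravenel filtration of the Burnside rings\\ and the cokernel of J}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
Burnside rings are filtered by the vanishing of the marks on subgroups with few generators, and we determine which stable maps to the sphere factor through each step of this filtration. At odd primes, the first step gives exactly the cokernel of~J, and a single element for the Heisenberg group suffices: this is a Kahn--Priddy theorem for the cokernel of~J. At all primes, every later step gives the same maps as the first.
\end{abstract}

\section*{Introduction}

Finite groups account for all of the stable homotopy of spheres: this is the content of the Kahn--Priddy theorem. In this paper we determine how much of the chromatic filtration can be recovered from finite groups by counting fixed points of subgroups with boundedly many generators.

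Fix a prime~$p$, and let~$\SS$ be the~$p$-local sphere. An element~$y$ of the Burnside ring~$\A(G)$ of a finite group~$G$ has a Segal map
\[
\alpha(y)\colon\Sip\B G\longrightarrow\SS.
\]
The chromatic ideal~$\I_{n,p}(G)$ consists of those~$y$ for which~$\alpha(y)$ becomes null in the~$\E(n)$-local sphere~$\L_n\SS$. The Ravenel ideal~$\J_m(G)$ consists of those~$y$ whose fixed point counts vanish for all subgroups with at most~$m$ generators.

Ravenel conjectured that~$\J_n(G)\subseteq\I_{n,p}(G)$, see~\cite[Conjecture~3.3]{Szymik}. The character theory of Hopkins, Kuhn, and Ravenel~\cite{HKR} supports this correspondence between heights and numbers of generators. Szymik~\cite{Szymik} proved the conjecture for~$n=0$, and for~$n=1$ at odd primes. He disproved it for~$n=1$ at the prime~$2$, and he pointed to the groups of Kriz~\cite{Kriz} as an obstacle at greater heights.

We compare the two filtrations by asking which stable maps from finite complexes to~$\SS$ factor through an element of some~$\J_m(G)$. For~$m=0$ and connected complexes, all of them do, by the theorem of Kahn and Priddy~\cite{KahnPriddy}. The conjecture would force these maps deeper and deeper into the chromatic filtration as~$m$ grows.

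The answer turns out to be independent of~$m\ge1$. Our main result, Theorem~\ref{thm:main}, says that for~$p$ odd, for a connected finite complex~$X$, and for any~$m\ge1$, the following conditions on a map~$f\colon\Sigma^\infty X\to\SS$ are equivalent.
\begin{enumerate}
\item[(1)] {\it The map~$f$ lies in the cokernel of~$\J$, that is, it is null in~$\L_1\SS$.}
\item[(2)] {\it It factors through~$\alpha(\delta)$, where~$\delta$ is one explicit element in the Burnside ring of the Heisenberg group of order~$p^3$.}
\item[(3)] {\it It factors through~$\alpha(z)$ for some finite~$p$-group~$G$ and some~$z\in\J_m(G)$.}
\end{enumerate}
At the prime~$2$, it is still true that~(1) implies~(3), and that~(3) does not depend on~$m$. Thus, once all groups are admitted, subgroups with any bounded number of generators tell us no more about stable homotopy than cyclic subgroups do. As a consequence, a ring spectrum that annihilates one step of the Ravenel filtration for all groups is~$\K(n)$-acyclic for all~$n\ge2$. In particular, no change of indexing can repair the conjecture.

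The closest earlier work on the first step is that of Feshbach~\cite{Feshbach}, who used Burnside rings to produce essential maps into the cokernel of~J, and that of Mitchell~\cite{Mitchell}, who showed that the algebraic K-theory of the integers annihilates the cokernel of~J. Our argument there is a transfer argument for finite classical groups, in the tradition of~\cite{HarrisSegal},~\cite{Priddy}, and~\cite{Mitchell}. We combine it with the description of~$\J_1(G)$ by Tornehave and Bouc.

Most of the work lies in the passage from~$\J_1$ to~$\J_m$. It uses pro-$p$ groups which carry prescribed stable homotopy classes although their finitely generated subgroups are free. These were suggested by the Kan--Thurston theorem~\cite{KanThurston}, together with a theorem of Wilton and Zalesskii~\cite[Theorem~F]{WZ} on profinite completions of hyperbolic groups. Our construction uses neither.

Section~\ref{sec:images} fixes notation, and Section~\ref{sec:first} treats the first step of the filtration. The pro-$p$ groups are built in Section~\ref{sec:covers}. In Section~\ref{sec:congruence} we use them to make marks highly divisible by~$p$, and in Section~\ref{sec:collapse} to make them vanish. Section~\ref{sec:examples} contains examples and consequences.

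\section{The Ravenel filtration and its images}\label{sec:images}

\subsection{Burnside rings}

All spectra are localized at~$p$. For a subgroup~$K\le G$, the mark~$\Phi^K\colon\A(G)\to\ZZ$ counts~$K$-fixed points. We write~$K^g=g^{-1}Kg$ and~${}^gK=gKg^{-1}$. Marks of transfers are given by
\begin{equation}\label{eq:marks}
\Phi^K(\tr_U^Gy)=\sum_{gU\in(G/U)^K}\Phi^{K^g}(y).
\end{equation}
The ideal~$\J_m(G)$ is the common kernel of the~$\Phi^K$ for the subgroups~$K$ with at most~$m$ generators. These ideals are preserved by transfers and by restrictions along homomorphisms, and the Segal map~$\alpha$ is compatible with both operations. The elements of~$\J_1(G)$ are the virtual~$G$-sets with character zero. They are known as {\it Brauer relations}.

\begin{example}\label{ex:theta}
Let~$V_r=\FF_p^r$. Summing over all subspaces~$W$, with~$c$ the codimension of~$W$, put
\[
\theta_r=\sum_W(-1)^cp^{(c-1)(c-2)/2}\,[V_r/W].
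\]
The mark at~$K$ is~$p\sum_{W\ge K}(-1)^cp^{c(c-1)/2}$. By M\"obius inversion in the lattice of subspaces, this is~$p$ for~$K=V_r$ and zero otherwise.
\end{example}

\begin{example}\label{ex:delta}
For odd~$p$, let~$\He$ be the non-abelian group of order~$p^3$ and exponent~$p$. Let~$Z$ be its centre, and let~$I$ and~$I'$ be non-conjugate non-central subgroups of order~$p$. Any two such pairs differ by an automorphism. The element
\[
\delta=[\He/I]-[\He/IZ]-[\He/I']+[\He/I'Z]
\]
has marks~$-p$ at~$IZ$ and~$p$ at~$I'Z$, and its other marks vanish. It is therefore a Brauer relation, and its restriction to~$I'Z\cong V_2$ is~$\theta_2$.
\end{example}

\subsection{The images in stable cohomotopy}

\begin{definition}
For a finite spectrum~$X$, let~$\R_m(X)\subseteq[X,\SS]$ be the set of composites~$\alpha(y)g$, where~$G$ is a finite~$p$-group,~$y\in\J_m(G)$, and~$g\colon X\to\Sip\B G$ is any map.
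\end{definition}

Admitting all finite groups would not change~$\R_m(X)$, since every~$g$ lifts to a Sylow~$p$-subgroup by means of the transfer. Since~$y$ has virtual cardinality zero, we may also regard~$\alpha(y)$ as a map on the reduced summand~$\Sigma^\infty\B G$.

\section{Brauer relations and the first chromatic layer}\label{sec:first}

In this section,~$X$ is a connected pointed finite complex.

\subsection{Finite classical groups}

If~$p$ is odd, choose a prime~$\ell$ that generates~$(\ZZ/p^2)^\times$, put~$\Pi_\nu=\mathrm{GL}_\nu(\FF_\ell)$, and let~$\kk$ be the algebraic K-theory spectrum of~$\FF_\ell$. If~$p=2$, put~$\ell=3$ and~$\Pi_\nu=\mathrm{O}_\nu(\FF_3)$, and let~$\kk$ be the K-theory spectrum of non-degenerate symmetric bilinear forms over~$\FF_3$. The unit~$\SS\to\kk$ is induced by the permutation matrices~$\Sigma_\nu\to\Pi_\nu$.

We need two classical facts. First, by the group completion theorem~\cite{McDuffSegal}, the compatible maps
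\begin{equation}\label{eq:completion}
\mathrm{colim}_\nu\,\B\Sigma_\nu\longrightarrow\Omega^\infty_0\SS
\qquad\text{and}\qquad
\mathrm{colim}_\nu\,\B\Pi_\nu\longrightarrow\Omega^\infty_0\kk
\end{equation}
are isomorphisms in~$p$-local homology. Second, the cover~$\tau_{\ge1}\kk$ is equivalent to~$\tau_{\ge1}\L_{\K(1)}\SS$. See~\cite{Quillen} and~\cite[Chapter~VIII]{May} for odd~$p$, and~\cite{Friedlander} and~\cite[Theorem~4.0.1]{CarmeliYuan} for~$p=2$.

\begin{lemma}\label{lem:k}
If~$f\colon\Sigma^\infty X\to\SS$ is null in~$\L_1\SS$, then it is null in~$\kk$.
\end{lemma}

\begin{proof}
As~$X$ is connected, the image of~$f$ in~$\kk$ lifts to a map~$f'$ into~$\tau_{\ge1}\kk$. The cofibre of~$\L_1\tau_{\ge1}\kk\to\L_1\kk$ is a rational Eilenberg--Mac Lane spectrum in degree zero. Hence~$f'$ is null in~$\L_1\tau_{\ge1}\kk$, and therefore in~$\L_{\K(1)}\SS$. There are no essential maps from~$\Sigma^\infty X$ to~$\Sigma^{-1}\tau_{\le0}\L_{\K(1)}\SS$, so that~$f'$ is null.
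\end{proof}

\begin{lemma}\label{lem:s}
Let~$\nu=(p-1)j$ with~$j$ odd, and let~$\chi$ be the Brauer character of the standard representation of~$\Pi_\nu$. There is an element~$s\in\A(\Pi_\nu)_{(p)}$ whose character agrees with~$\chi-\nu$ on all~$p$-elements.
\end{lemma}

\begin{proof}
The group~$Q=C_p\wr\Sigma_j$ acts on sets with~$pj$ and~$j$ elements, and it acts faithfully on the kernel of~$\FF_\ell^{pj}\to\FF_\ell^j$. This embeds~$Q$ into~$\Pi_\nu$; for~$p=2$ the image is the group of signed permutation matrices. The order formulas show that both groups have order of~$p$-adic valuation~$j+v_p(j!)$. By construction,~$\chi-\nu$ agrees on the~$p$-elements of~$Q$ with the character of an element~$s_Q\in\A(Q)$.

Let~$u$ be the character of~$\Pi_\nu/Q$. Then~$\tr(s_Q)$ has character~$u\cdot(\chi-\nu)$ on~$p$-elements. The values of~$u$ on these are prime to~$p$, so that there is a polynomial~$h$ over~$\ZZ_{(p)}$ with~$h(u)u=1$ on them. Take~$s=h([\Pi_\nu/Q])\cdot\tr(s_Q)$.
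\end{proof}

\subsection{A Kahn--Priddy theorem for the cokernel of J}

\begin{theorem}\label{thm:first}
At every prime, a map~$f\colon\Sigma^\infty X\to\SS$ that is null in~$\L_1\SS$ lies in~$\R_1(\Sigma^\infty X)$.
\end{theorem}

\begin{proof}
Apply~$\Sigma^\infty$ to the adjoint~$X\to\Omega_0^\infty\SS$ of~$f$. By~\eqref{eq:completion} and the finiteness of~$X$, the result factors through a map~$g\colon\Sigma^\infty X\to\Sigma^\infty\B\Sigma_\nu$. We have~$f=\alpha(y)g$, where~$y$ is the defining~$\Sigma_\nu$-set minus~$\nu$ points. By Lemma~\ref{lem:k} and~\eqref{eq:completion}, the composite of~$g$ with the map to~$\Sigma^\infty\B\Pi_\nu$ is null once~$\nu$ is large. We choose such a~$\nu$ as in Lemma~\ref{lem:s}. Then
\[
f=\alpha(y-s|_{\Sigma_\nu})\,g.
\]
The restriction of~$y-s$ to a Sylow~$p$-subgroup~$G$ of~$\Sigma_\nu$ has character zero. It remains to lift~$g$ to~$\Sigma^\infty\B G$, and to move the denominator of~$s$, which is a~$p$-local unit, into~$g$.
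\end{proof}

\begin{theorem}\label{thm:KP}
Let~$p$ be odd. The sequence
\[
[\,\Sigma^\infty X,\Sip\B\He\,]\overset{\alpha(\delta)}{\longrightarrow}[\,\Sigma^\infty X,\SS\,]\longrightarrow[\,\Sigma^\infty X,\L_1\SS\,]
\]
is exact, and the image of the first map is~$\R_1(\Sigma^\infty X)$.
\end{theorem}

\begin{proof}
At odd primes, Brauer relations are null in~$\L_1\SS$ by~\cite[Theorem~4.4]{Szymik}. With Theorem~\ref{thm:first}, this identifies the kernel of the second map with~$\R_1(\Sigma^\infty X)$.

By the theorem of Tornehave and Bouc, see~\cite[Corollary~6.16]{Bouc} or~\cite[Theorem~5.3]{BD}, every Brauer relation~$y$ of a~$p$-group~$G$ of odd order is an integral combination of elements~$\tr_U^G\phi^*\theta_2$ and~$\tr_U^G\phi^*\delta$, for homomorphisms~$\phi$ from subgroups~$U\le G$ to~$V_2$ and to~$\He$. As~$\theta_2$ is a restriction of~$\delta$, the second kind suffices. Thus~$\alpha(y)$ factors through~$\alpha(\delta)$.
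\end{proof}

\section{Covers by locally free groups}\label{sec:covers}

We now replace a finite~$p$-group by a pro-$p$ group whose finitely generated subgroups are free, without losing a given stable map into its classifying space.

\subsection{A vanishing criterion}

Actions on spectra are understood in the Borel sense. Let~$\Gamma$ be a finite group with a homomorphism to an elementary abelian~$p$-group~$T$. A spectrum with a~$\Gamma$-action will be called {\it$(w,s)$-induced} if it has a filtration with~$w$ quotients, each a finite sum of spectra induced from subgroups whose image in~$T$ has rank at most~$s$. This property is preserved by homotopy orbits for normal subgroups in the kernel of~$\Gamma\to T$.

For~$T=V_t^w$, let~$E_T$ be the product of~$w$ Cayley graphs of~$V_t$. This is a free~$T$-complex of dimension~$w$, with a distinguished vertex.

\begin{lemma}\label{lem:vanishing}
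Let~$Q$ be a finite group, let~$X$ be a spectrum with a~$Q$-action such that~$p^a\mathrm{id}_X$ is equivariantly null, and let~$T=V_{a+s}^w$. Let~$Y$ be~$(w,s)$-induced for~$Q\times T$. For every~$(Q\times T)$-map~$X\wedge(E_T)_+\to Y$, the resulting~$Q$-map~$X\to Y\to Y_{hT}$ is null.
\end{lemma}

\begin{proof}
We use induction on~$w$, the case~$w=0$ being trivial. Write~$T=T'\times V$ with~$V=V_{a+s}$, and put~$Q'=Q\times T'$ and~$X'=X\wedge(E_{T'})_+$. Restriction to a vertex of the last graph gives a~$Q'$-map~$X'\to Y$. Its homotopy class is fixed by~$V$, because the graph is connected.

Let~$Y\to Y''$ be the last quotient of the filtration, with fibre~$Y'$. Inducing in stages, we write~$Y''$ as a finite sum of spectra induced from subgroups~$Q'\times W$, with~$W\le V$ of rank at most~$s$. Over~$Q'$, each of these splits into~$[V:W]$ summands that~$V$ permutes transitively. The components of a~$V$-invariant class all have the same image in the homotopy orbits of~$V$. Since~$p^a$ divides~$[V:W]$, the~$Q'$-map~$X'\to Y''_{hV}$ is null. Therefore~$X'\to Y_{hV}$ lifts to~$Y'_{hV}$, which is~$(w-1,s)$-induced for~$Q\times T'$, and the inductive hypothesis applies.
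\end{proof}

\subsection{Coinduced covers}

Let~$\Gamma$ be a finite~$p$-group. Suppose that we are given some subgroups~$S\le\Gamma$, each with a surjection~$\tilde S\to S$ from a pro-$p$ group. Pull~$\tilde S\wr\Sigma_{\Gamma/S}\to S\wr\Sigma_{\Gamma/S}$ back along the monomial embedding~$\Gamma\to S\wr\Sigma_{\Gamma/S}$, and take the fibre product over~$\Gamma$ of the results. This gives a surjection~$\tilde\Gamma\to\Gamma$ from a pro-$p$ group, the {\it coinduced cover}. It has two formal properties. For each of the given~$S$, the projection from the preimage of~$S$ in~$\tilde\Gamma$ to~$S$ factors through~$\tilde S$. And the pullback of~$\tilde\Gamma$ along a surjection onto~$\Gamma$ is coinduced from the preimages of the subgroups~$S$.

\begin{proposition}\label{prop:lift}
Let~$Q$ and~$X$ be as in Lemma~\ref{lem:vanishing}, with~$X$ built from finitely many free~$Q$-cells of dimension at most~$w$. Put~$T=V_{a+s+w}^w$. Let~$\Gamma\to Q\times T$ be a surjection of finite~$p$-groups with kernel~$\Gamma_0$. Let~$\tilde\Gamma$ be a finite cover, coinduced from subgroups whose images in~$T$ have rank at most~$s$. Write~$\Gamma_1$ and~$\tilde\Gamma_1$ for the kernels of the projections to~$Q$. For every~$(Q\times T)$-map
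\[
X\wedge(E_T)_+\longrightarrow\Sip\B\Gamma_0,
\]
the resulting~$Q$-map~$X\to\Sip\B\Gamma_1$ lifts to~$\Sip\B\tilde\Gamma_1$.
\end{proposition}

\begin{proof}
We have~$\B\tilde\Gamma=Z_{h\Gamma}$, where~$Z$ is the product of the~$\Gamma$-spaces coinduced from the~$S$-spaces~$\E\tilde S/\ker(\tilde S\to S)$. Thus~$Z$ is a product of connected spaces~$Z_i$, indexed by the~$\Gamma$-set~$\coprod\Gamma/S$. For a set~$J$ of indices, let~$Z_J$ be the partial product, and put
\[
Y_j=\mathrm{holim}_{|J|\le j}\,\Sip Z_J.
\]
These spectra form a~$\Gamma$-equivariant tower from~$\Sip Z$ down to~$Y_0=\SS$. The fibre of~$Y_j\to Y_{j-1}$ is the sum, over~$|J|=j$, of the total fibres of the~$J$-cubes, and these are equivalent to~$\bigwedge_{i\in J}\Sigma^\infty Z_i$. That fibre is therefore~$j$-connective, and it is induced from the stabilizers of the sets~$J$. Such a stabilizer has a subgroup of index at most~$j$ that is subconjugate to some~$S$. Hence the cofibre~$C$ of~$Y_w\to\SS$ is~$(w,s+w)$-induced.

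By Lemma~\ref{lem:vanishing}, applied to~$C_{h\Gamma_0}$, the composite~$X\to\SS_{h\Gamma_1}\to C_{h\Gamma_1}$ is null. Thus our map lifts to~$(Y_w)_{h\Gamma_1}$. It lifts further to~$(\Sip Z)_{h\Gamma_1}=\Sip\B\tilde\Gamma_1$, because the fibre of~$\Sip Z\to Y_w$ is~$(w+1)$-connective.
\end{proof}

\subsection{Flexible groups}

From now on, pro-$p$ groups are second countable, subgroups are closed, homomorphisms are continuous, and {\it free} means free pro-$p$. The rank~$d(K)$ is the minimal number of generators, and~$\H^i(K)=\H^i(K;\FF_p)$. Given a homomorphism~$P\to G$ and a subgroup~$L\le G$, we write~$P_L$ for the preimage of~$L$. We will use the following standard facts, see~\cite[Sections~3.6, 7.7, and~8.6]{RZ}.
\begin{enumerate}
\item[(F1)] A pro-$p$ group~$F$ is free if and only if~$\H^2(F)=0$. In that case, its subgroups are free, homomorphisms from~$F$ lift along surjections of pro-$p$ groups, and~$\H^1(F;-)$ is right exact on finite~$\FF_p[F]$-modules.
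\item[(F2)] An open subgroup~$U$ of a free group~$F$ of finite rank satisfies Schreier's formula~$d(U)-1=[F:U](d(F)-1)$.
\item[(F3)] A non-trivial finitely generated normal subgroup of a free group of finite rank is open.
\end{enumerate}

\begin{definition}\label{def:flexible}
A pro-$p$ group~$P$ is {\it flexible} if, for every~$m$ and every finite quotient~$G$, there is a finite quotient~$P\to G'\to G$ with the following property. Whenever~$L\le G'$ has rank at most~$m$ and non-trivial image in~$G$, and~$N$ is its normalizer, the projection~$P_N\to N$ factors through a free group of finite rank.
\end{definition}

Such a factorization then exists for every subgroup of~$N$ as well. In particular, {\it finitely generated subgroups~$K$ of flexible groups are free}: any class in~$\H^2(K)$ is inflated from the image of~$K$ in a large finite quotient of~$P$, and hence from a free group.

For a finite spectrum~$X$, let~$\{X,\B P\}$ be the inverse limit of the groups~$[X,\Sip\B G]$ over the finite quotients~$G$ of~$P$.

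\begin{theorem}\label{thm:cover}
Let~$X$ be a finite spectrum whose identity has finite order, and let~$H$ be a finite~$p$-group. Every map~$X\to\Sip\B H$ lifts to~$\{X,\B P\}$ for some flexible group~$P$ with a surjection onto~$H$.
\end{theorem}

\begin{proof}
Suppose that we are given a pro-$p$ group~$P_0$, an element~$g_0\in\{X,\B P_0\}$, a finite quotient~$G$, and a number~$m$. We will construct a surjection~$P_1\to P_0$ such that~$g_0$ lifts and~$P_1$ satisfies Definition~\ref{def:flexible} for this~$G$ and~$m$. That property is inherited by every group that surjects onto~$P_1$. The theorem follows by iteration, starting from~$H$: we let~$m$ tend to infinity, and we choose the finite quotients diagonally, so that they are cofinal in the inverse limit~$P$.

Let~$p^a$ annihilate~$X$, and let~$w\ge1$ bound the dimensions of its cells. Put
\[
Q=V_{a+m+w}^w,\qquad T=V_{a+2m+1+2w}^{2w},\qquad\Gamma=G\times Q\times T.
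\]

{\it The first cover.} For each~$S\le\Gamma$ of rank at most~$2m+1$, choose a surjection~$F\to S$ from a free group of finite rank. Consider tuples~$(h_1,\dots,h_m,u_0,\dots,u_m)$ in~$F$ such that some~$h_i$ is non-trivial in~$G$ and the~$u_j$ are linearly independent in~$Q$. The~$u_j$ cannot all normalize~$\langle h_1,\dots,h_m\rangle$. Otherwise, by~(F3) and~(F2), the entire tuple would generate a group of rank at most~$m$. By compactness, the same holds in some finite quotient~$F\to\tilde S\to S$.

Let~$G'\to\Gamma$ be coinduced from these~$\tilde S$. If~$L\le G'$ has rank at most~$m$ and non-trivial image in~$G$, then the image of its normalizer in~$Q$ has rank at most~$m$. For otherwise we would find a tuple as above in~$G'$, with the~$u_j$ normalizing~$L$. Its image in~$\Gamma$ would generate one of the subgroups~$S$, and we could map the tuple to~$\tilde S$.

{\it The second cover.} Let~$G''\to G'$ be coinduced from surjections~$F_N\to N$, where~$N$ runs through the normalizers of these subgroups~$L$, and~$F_N$ is free of finite rank. The group~$P_1=P_0\times_GG''$ has the required property, with the finite quotient~$G'$.

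{\it The lift.} Replace~$P_0$ by a finite quotient~$G^+$ that dominates~$G$, and each~$F_N$ by a finite quotient that dominates~$N$. The resulting finite quotients of~$P_1$ are cofinal. We apply Proposition~\ref{prop:lift} to the~$Q$-spectrum~$X\wedge(E_Q)_+$, the group~$G^+\times Q\times T$, and the map
\[
X\wedge(E_Q)_+\wedge(E_T)_+\longrightarrow X\overset{g_0}{\longrightarrow}\Sip\B G^+.
\]
This yields a~$Q$-map from~$X\wedge(E_Q)_+$ to~$\Sip\B\ker(G^+\times_GG'\to Q)$. We apply the proposition to this map and to the second cover, with the pair~$(1,Q)$ in the role of~$(Q,T)$. The result is a lift of~$g_0$ to our finite quotient of~$P_1$. The sets of such lifts are finite and non-empty, and so their inverse limit is non-empty.
\end{proof}

The Burnside ring~$\A(P)$ of a pro-$p$ group is the union of the Burnside rings of its finite quotients. Marks, restrictions, transfers from open subgroups, and the ideals~$\J_m(P)$ are defined as before. An element~$g\in\{X,\B P\}$ defines a homomorphism~$\A(P)\to[X,\SS]$, $y\mapsto\alpha(y)g$.

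\begin{definition}
An element of~$\A(P)$ is {\it negligible} if it is a sum of elements~$\tr_U^P\phi^*x$, where~$U$ is open,~$\phi\colon U\to F$ is a homomorphism to a free group of finite rank, and~$x\in\J_1(F)$.
\end{definition}

\begin{proposition}\label{prop:negligible}
If~$X$ is as in Theorem~\ref{thm:cover} and~$n$ is negligible, then~$\alpha(n)g=0$ for all~$g\in\{X,\B P\}$.
\end{proposition}

\begin{proof}
After composing~$g$ with the transfer and with~$\phi$, we may assume that~$P=F$ and~$n\in\J_1(F)$. A basis of~$F$ gives compatible maps from a wedge~$W$ of circles to the classifying spaces of the finite quotients of~$F$. By~(F1), these induce an isomorphism in mod~$p$ homology in the inverse limit. The dual of~$X$ is bounded below with finite homotopy groups, and inverse limits of finite groups are exact. The Atiyah--Hirzebruch spectral sequence therefore gives~$[X,\Sip W]\cong\{X,\B F\}$. Finally,~$\alpha(n)$ vanishes on~$W$, because~$n$ restricts to zero on cyclic subgroups.
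\end{proof}

\section{Marks modulo powers of the prime}\label{sec:congruence}

In this section,~$P$ is a flexible group and~$m\ge2$. We show that the marks of a Brauer relation, on subgroups of rank at most~$m$, can be made highly divisible by subtracting a negligible element. Burnside rings of~$p$-groups have no non-trivial idempotents, and the task is to find a substitute for partitions of unity.

\subsection{The space of subgroups}

Let~$\cX_r$ be the space of subgroups of~$P$ of rank at most~$r$, where two subgroups are close if they have the same image in a large finite quotient. It is metrizable and totally disconnected, and it is compact as an image of~$P^r$. Marks are locally constant functions on it. Put~$\cY=\cX_m\setminus\cX_1$. The marks of an element of~$\J_1(P)$ have compact support in~$\cY$.

If a subgroup~$K'$ contains~$K\in\cY$ with finite index~$i>1$, then~(F2) gives
\begin{equation}\label{eq:index}
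i<d(K)\qquad\text{and}\qquad2\le d(K')<d(K).
\end{equation}

\begin{lemma}\label{lem:root}
For~$K\in\cY$, there is a largest subgroup~$\hat K$ that contains~$K$ with finite index. It contains~$N_P(K)$, and it is its own normalizer.
\end{lemma}

\begin{proof}
By~(F3) and~\eqref{eq:index}, the finitely generated subgroups of~$N_P(K)/K$ have bounded order, so that this group is finite. We now use induction on~$d(K)$. Recall that a proper open subgroup of a pro-$p$ group is not its own normalizer. If~$N_P(K)=K$, it follows that~$\hat K=K$ will do. Otherwise, put~$\hat K=\widehat{N_P(K)}$. If~$K'\ne K$ contains~$K$ with finite index, then~$K_1=N_{K'}(K)$ has smaller rank than~$K$, and~$\hat K_1$ contains both~$K'$ and~$N_P(K)$. Hence~$K'\le\hat K_1\le\hat K$. The last claim follows from maximality.
\end{proof}

The {\it class}~$[K]$ is the set of all~$K'\in\cY$ with~$\hat K'=\hat K$. It is finite by~\eqref{eq:index}. A subset of~$\cY$ is {\it saturated} if it is a union of classes.

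\begin{lemma}\label{lem:saturated}
Every neighbourhood~$O$ of a class~$C$ contains a compact open saturated neighbourhood of~$C$.
\end{lemma}

\begin{proof}
Suppose that~$K_i\to K$ in~$\cY$ and~$K_i'\in[K_i]$. Along a subsequence we have~$\hat K_i\to H$ and~$K'_i\to K'$ in~$\cX_m$. The indices are bounded, so that~$K$ and~$K'$ are open in~$H$. Thus~$H$ and~$K'$ lie in~$[K]$. We may assume that~$O$ is compact and open. It follows that the saturated set~$O'=\{K:[K]\subseteq O\}$ is open, and that the sets~$\cZ_r=\{K:d(\hat K)\le r\}$ are closed in~$\cY$.

Starting from~$\cZ_1=\emptyset$, we construct continuous functions~$f_r\colon\cZ_r\to\{0,1\}$ that are constant on classes, equal to one on~$C\cap\cZ_r$, and zero outside~$O'$. Given~$f_{r-1}$, choose a continuous function~$h\colon\cY\to\{0,1\}$ that is one on the compact set~$C\cup f_{r-1}^{-1}(1)$ and zero on the closed set~$(\cY\setminus O')\cup f_{r-1}^{-1}(0)$. Put~$f_r(K)=h(\hat K)$.

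To check continuity, let~$K_i\to K$ in~$\cZ_r$, with~$\hat K_i\to H$. We need~$h(H)=h(\hat K)$. If~$H\ne\hat K$, then~$d(\hat K)<d(H)\le r$. In that case, both groups lie in one class of~$\cZ_{r-1}$, on which~$h$ is constant. Finally,~$f_m^{-1}(1)$ is the required neighbourhood.
\end{proof}

\subsection{Linear marks}

For a pro-$p$ group~$U$, let
\[
\Lambda(U)=\Big(\bigoplus_{V\le U\text{ open}}\H^1(V)\Big)_U
\]
be the group of coinvariants under conjugation. We write its generators as pairs~$(V,b)$. There are evident transfers, and restrictions are defined by the double coset formula.

For~$K\le U$ with normalizer~$N$ in~$U$, we define the {\it linear mark}~$\lambda_K\colon\Lambda(U)\to\H^1(N)$ as follows. By Shapiro's lemma,~$b$ is a class in~$\H^1(U;\FF_p[U/V])$. Restrict it to~$N$, and apply the map~$\FF_p[U/V]\to\FF_p$ that adds up the coefficients of the~$K$-fixed cosets. Linear marks commute with restrictions along homomorphisms. The analogue of~\eqref{eq:marks} is
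\begin{equation}\label{eq:linear}
\lambda_K(\tr_V^Ue)=\sum_{uV\in N\backslash(U/V)^K}\cor_{N\cap{}^uV}^N\,{}^u\lambda_{K^u}(e).
\end{equation}
For an open subgroup~$K$, it follows that~$\lambda_K(V,b)=0$ unless~$K$ is subconjugate to~$V$, and that~$\lambda_K(K,b)=\cor_K^Nb$. If~$U$ is free, then the right exactness in~(F1) shows that
\begin{equation}\label{eq:cor}
\cor\colon\H^1(K)_{N/K}\longrightarrow\H^1(N)
\end{equation}
is an isomorphism. For this reason, linear marks are not subject to congruences.

\begin{lemma}\label{lem:detect}
Let~$H\in\cY$ and~$e\in\Lambda(H)$. If~$\lambda_K(e)=0$ for all open subgroups~$K\le H$ in~$\cY$, then~$e$ is a sum of pairs~$(V,b)$ with~$d(V)>m$.
\end{lemma}

\begin{proof}
Otherwise, choose~$K\in\cY$ of minimal index at which~$e$ has a non-zero component. By~\eqref{eq:index}, no other component contributes to~$\lambda_K(e)$. This contradicts the injectivity of~\eqref{eq:cor}.
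\end{proof}

\begin{lemma}\label{lem:realize}
Let~$U\le P$ be open, let~$a\in\H^1(U)$, and let~$\rho$ be a homomorphism from~$U$ to a finite~$p$-group. Let~$D\subseteq\cY$ be compact, open, and invariant under conjugation by~$U$. There is an element~$e\in\Lambda(U)$ with
\[
\lambda_K(e)=1_D(K)\cdot a|_{N_U(K)}
\]
for all~$K\le U$ in~$\cY$, which is a sum of pairs~$(V,b)$ such that the homomorphism~$(\rho|_V,b)$ factors through a free group of finite rank.
\end{lemma}

\begin{proof}
Choose a finite quotient~$G$ of~$P$ whose kernel lies in~$U$ and is killed by~$a$ and~$\rho$, and such that the image in~$G$ decides whether a member of~$\cX_m$ lies in~$D$. Members of~$D$ then have non-trivial image. Let~$G'$ be as in Definition~\ref{def:flexible}. Let~$L\le G'$ be the image of a member of~$D$ contained in~$U$, and let~$N$ be its normalizer in the image of~$U$. Factor the projection as~$P_N\to F\to N$, with~$F$ free of finite rank. Both~$a$ and~$\rho$ are defined on~$N$, and hence on~$F$.

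Let~$L'$ run through the subgroups of~$N$ up to conjugacy. By the surjectivity of~\eqref{eq:cor} and descending induction on~$|L'|$, there is a sum~$e_L=\sum(F_{L'},b_{L'})$ whose linear mark at~$F_{L'}$ is~$a$ for~$L'=L$ and zero otherwise. A subgroup~$K\le F$ with image~$L'$ fixes the same cosets as~$F_{L'}$ does. Therefore~$\lambda_K(e_L)$ is the restriction of~$a$ if~$K$ has image~$L$, and zero otherwise.

Restrict~$e_L$ to~$P_N$ and transfer it to~$U$. In~\eqref{eq:linear}, only cosets~$uP_N$ for which~$K^u$ has image~$L$ can contribute. There is at most one of them; it is fixed by~$N_U(K)$, and it contributes~$a$. Now sum over representatives of the~$U$-conjugacy classes of the groups~$L$.
\end{proof}

\subsection{Successive approximation}

Fix~$y\in\J_1(P)$ and a power~$q$ of~$p$. Write~$y=\pi^*y_0$, with~$\pi\colon P\to G$ a finite quotient and~$y_0\in\J_1(G)$. Choose surjections
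\[
G=G_0\longrightarrow G_1\longrightarrow\dots\longrightarrow G_t=1
\]
whose kernels are central and identified with~$\FF_p$.

For a pro-$p$ group~$K$, let~$C(K)$ be the free abelian group on~$\Hom(K,G)$. An element~$\xi=\sum c_\rho[\rho]$ gives a Brauer relation~$\xi y_0=\sum c_\rho\,\rho^*y_0$ of~$K$. Let~$C_i(K)$ be the free~$\ZZ/q$-module on~$\Hom(K,G_i)$. The map~$C(K)\to C_i(K)$ is onto if~$K$ is free. For~$i<t$, the group~$\H^1(K)$ acts on~$\Hom(K,G_i)$ by pointwise multiplication, and we call
\[
([a_1]-1)\cdots([a_j]-1)[\rho]\in C_i(K)
\]
a {\it monomial of degree~$j$}. Let~$C^{i,j}(K)\subseteq C(K)$ be the preimage of the span of these monomials.

For~$H\in\cY$, let~$M^{i,j}(H)\subseteq\A(H)$ be spanned by two kinds of elements: the transfers~$\tr_K^H(\xi y_0)$ with~$K\le H$ open and~$\xi\in C^{i,j}(K)$, and the elements whose marks vanish at all open subgroups that lie in~$\cY$. By~\eqref{eq:index}, the second kind includes all transfers from subgroups of rank greater than~$m$. The groups~$M^{i,j}(H)$ are preserved by conjugation, and by restriction and transfer along open inclusions in~$\cY$. We say that~$x\in\J_1(P)$ has {\it level~$(i,j)$} if~$x|_H\in M^{i,j}(H)$ for all~$H\in\cY$.

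In the next two lemmas, we have~$i<t$ and~$j\ge1$, and congruences in~$\A(H)$ are taken modulo~$M^{i,j+1}(H)$.

\begin{lemma}\label{lem:cutoff}
Let~$U\le P$ be open and~$\xi\in C^{i,j}(U)$. Let~$D\subseteq\cY$ be compact, open, saturated, and~$U$-invariant. There is a negligible~$n\in\A(U)$ such that
\[
n|_H\equiv1_D(H)\cdot(\xi y_0)|_H
\]
for all~$H\le U$ in~$\cY$.
\end{lemma}

\begin{proof}
The image of~$\xi$ in~$C_i(U)$ is a sum of terms~$([a]-1)\mu$, with~$\mu$ a monomial of degree~$j-1$. For such a term, and for~$H\le U$ in~$\cY$, define
\[
\beta_H\colon\Lambda(H)\longrightarrow\A(H)/M^{i,j+1}(H),\qquad(K,b)\longmapsto\tr_K^H(\eta y_0),
\]
where~$\eta\in C(K)$ is any lift of~$([b]-1)\mu|_K$. Lifts exist since~$K$ is free, and two of them differ by an element of~$C^{i,j+1}(K)$. The formula is additive in~$b$, because
\[
([b+b']-1)-([b]-1)-([b']-1)=([b]-1)([b']-1).
\]
It is compatible with conjugation by~$U$, because that changes~$\mu$ by an inner automorphism of~$G_i$, and inner automorphisms of~$G$ fix~$y_0$. So~$\beta_H$ is well defined. The class of~$(\xi y_0)|_H$ is the sum of the classes~$\beta_H(H,a|_H)$ over all terms, and we treat one term at a time.

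Apply Lemma~\ref{lem:realize}, with~$\rho$ the product of the homomorphisms that occur in~$\mu$, to obtain~$e=\sum(V,b)$. For each pair, the element~$([b]-1)\mu|_V$ is pulled back along a homomorphism~$\phi_V$ to a free group of finite rank. On that free group, it has a lift~$\eta_V$. The element
\[
n=\sum\tr_V^U\phi_V^*(\eta_Vy_0)
\]
is negligible, and the double coset formula shows that~$n|_H$ represents~$\beta_H(e|_H)$. As~$D$ is saturated,~$e|_H$ and~$1_D(H)(H,a|_H)$ have the same linear marks at all open subgroups of~$H$ in~$\cY$. By Lemma~\ref{lem:detect}, they have the same image under~$\beta_H$.
\end{proof}

\begin{lemma}\label{lem:level}
If~$x$ has level~$(i,j)$, then~$x-n$ has level~$(i,j+1)$ for some negligible~$n$.
\end{lemma}

\begin{proof}
We first work near one class~$[H_0]$, with~$H_0=\hat H_0$. On this class,~$x$ has the same marks as a finite sum~$\sum_\kappa\tr_{K_\kappa}^{H_0}(\xi_\kappa y_0)$ with~$\xi_\kappa\in C^{i,j}(K_\kappa)$. Write the image of each~$\xi_\kappa$ as a sum of monomials. Choose an open normal subgroup~$N\le P$ such that~$N\cap H_0$ lies in every~$K_\kappa$ and is killed by the finitely many homomorphisms in these data. Put~$U=H_0N$ and~$U_\kappa=K_\kappa N$. Extending the homomorphisms trivially over~$N$, we get~$\xi_\kappa\in C^{i,j}(U_\kappa)$. The element
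\[
x'=\sum_\kappa\tr_{U_\kappa}^U(\xi_\kappa y_0)
\]
has the same marks as~$x$ on~$[H_0]$.

Since~$H_0$ is its own normalizer, the compact set of~$U$-conjugates of members of~$[H_0]$ is disjoint from its conjugate under any~$g\notin U$. There are only finitely many such conjugates. So~$[H_0]$ has a~$U$-invariant open neighbourhood~$O$, consisting of subgroups of~$U$, on which~$x$ and~$x'$ have the same marks, and with~${}^gO\cap O=\emptyset$ for~$g\notin U$. By Lemma~\ref{lem:saturated}, it contains a compact open saturated neighbourhood~$D_0$ of~$[H_0]$. This has finitely many conjugates, so that we may take it to be~$U$-invariant.

Let~$D\subseteq D_0$ be any compact, open, saturated, and~$U$-invariant subset. Apply Lemma~\ref{lem:cutoff} to each~$(U_\kappa,\xi_\kappa,D)$, and let~$n_D$ be the sum of the transfers to~$P$ of the resulting elements. For~$H\in\cY$, the double coset formula gives
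\[
n_D|_H\equiv\sum_\kappa\ \sum_{g\in H\backslash P/U_\kappa}1_D(H^g)\cdot\tr_{H\cap{}^gU_\kappa}^H\,{}^g\big((\xi_\kappa y_0)|_{H^g\cap U_\kappa}\big).
\]
Indeed, if~$H^g\cap U_\kappa$ has rank greater than~$m$, then the corresponding term is congruent to zero on both sides. Otherwise,~$H^g\cap U_\kappa$ lies in~$D$ if and only if~$H^g$ does. The right hand side vanishes if no conjugate of~$H$ lies in~$D$. If~$H\in D$, exactly the terms with~$g\in U$ remain, and they add up to~$x'|_H$. This is congruent to~$x|_H$, since~$[H]\subseteq O$. Thus~$n_D|_H\equiv x|_H$ whenever~$H$ is conjugate to a member of~$D$.

The support of the marks of~$x$ in~$\cY$ is compact. It is therefore covered by the conjugates of finitely many sets~$D_0$, for various~$H_0$. From each of these, remove the conjugates of the preceding ones, to obtain sets~$D$ as above. Let~$n$ be the sum of the~$n_D$. If~$H$ is conjugate to a member of some~$D$, this~$D$ is unique, and~$n|_H\equiv x|_H$. Otherwise,~$[H]$ misses the support, and both sides are congruent to zero.
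\end{proof}

\begin{proposition}\label{prop:congruence}
For every~$y\in\J_1(P)$ and every power~$q$ of~$p$, there is a negligible element~$n$ such that all marks of~$y-n$ on~$\cX_m$ are divisible by~$q$.
\end{proposition}

\begin{proof}
We may assume that~$y\ne0$. The pullback of~$y_0$ along the trivial homomorphism is zero. Hence~$y=([\pi]-[1])y_0$ has level~$(t-1,1)$.

There is a number~$j_0\ge1$ such that the~$j_0$-th power of the augmentation ideal of~$(\ZZ/q)[\H^1(K)]$ vanishes whenever~$d(K)\le m$. For such~$K$, the group~$C^{i,j_0}(K)$ is the kernel of~$C(K)\to C_i(K)$. If~$i>0$, this kernel is~$C^{i-1,1}(K)$, because the non-empty fibres of~$\Hom(K,G_{i-1})\to\Hom(K,G_i)$ are orbits of~$\H^1(K)$. So level~$(i,j_0)$ implies level~$(i-1,1)$. If~$i=0$, the kernel is~$qC(K)$, so that level~$(0,j_0)$ implies the asserted divisibility. Finitely many applications of Lemma~\ref{lem:level} take us there.
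\end{proof}

\section{The collapse of the Ravenel filtration}\label{sec:collapse}

\subsection{Marks with small support}

To pass from congruences to equalities, we need elements with arbitrarily small support whose marks have bounded~$p$-adic valuation. These cannot exist on cyclic subgroups, because the average of a character is an integer. They do exist from rank two on.

\begin{lemma}\label{lem:bump}
Let~$r\ge2$, and let~$F\to N$ be a surjection from a free group of finite rank onto a finite~$p$-group. Let~$L\le N$ be a normal subgroup of rank at most~$r$, and let~$v\colon N\to V_r$ be a homomorphism with~$v(L)=V_r$. There is an element of~$\A(F)$ whose mark at a subgroup~$K$ of rank at most~$r$ is~$p^2$ if~$K$ has image~$L$, and zero otherwise.
\end{lemma}

\begin{proof}
Call a subgroup~$K\le F_L$ of rank at most~$r$ a {\it section} if~$v(K)=V_r$. The kernel of~$v|_L$ is the Frattini subgroup, so that the sections are exactly the subgroups of rank at most~$r$ with image~$L$. Lift~$v$ to a homomorphism~$\sigma\colon F\to F_r$, where~$F_r$ is free of rank~$r$. It maps each section isomorphically onto~$F_r$.

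Put~$W=N/L$. Let~$a\in\H^1(F)$ be the first coordinate of~$v$, and use~\eqref{eq:cor} to write~$a=\cor(b)$ with~$b\in\H^1(F_L)$. The homomorphism
\[
c\colon F_L\longrightarrow\FF_p[W],\qquad c(k)=\sum_{g\in W}b(g^{-1}kg)\,g,
\]
is equivariant for conjugation by~$F$, and its augmentation is~$a|_{F_L}$. For a section~$K$, put~$c_K=c\circ(\sigma|_K)^{-1}$. This lies in the set of homomorphisms~$F_r\to\FF_p[W]$ with non-zero augmentation, and~$c_{{}^gK}=g\,c_K$. The group~$W$ acts freely on that set, since an element of~$\FF_p[W]$ with non-trivial stabilizer has augmentation zero. Choose a set~$\Delta$ of orbit representatives.

Next, let the generators of~$F_r$ act on the truncated free algebra
\[
\FF_p\langle x_1,\dots,x_r\rangle/(x_1,\dots,x_r)^{j+1}
\]
by left multiplication with the~$1+x_i$. The coinvariants have dimension one, and the words of length~$j$ span a trivial submodule of dimension~$r^j$. As~$r\ge2$, we can arrange that~$r^j\ge|W|$. The dual module~$M$ then has exactly~$p$ fixed vectors, and it surjects onto the vector space~$\FF_p[W]$ with the trivial action. Let~$F_L$ act on~$M$ through~$\sigma$. By~(F1), the class~$c$ lifts to~$\tilde c\in\H^1(F_L;M)$.

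For~$h\in\H^1(F_r;M)$, let~$M_h$ be the set~$M$ with the affine action of~$F_L$ given by a cocycle for~$\tilde c-\sigma^*h$. A section~$K$ has fixed points on~$M_h$ for exactly one~$h$, and then it has~$p$ of them. This~$h$ maps to~$c_K$ in~$\Hom(F_r,\FF_p[W])$. Let~$\Omega$ be the disjoint union of the~$M_h$ for which~$h$ maps into~$\Delta$. A section~$K$ has~$p$ fixed points on~$\Omega$ if~$c_K\in\Delta$, and none otherwise.

By~\eqref{eq:marks}, the element~$\tr_{F_L}^F[\Omega]$ has mark~$p$ at every section, and mark zero at subgroups not contained in~$F_L$. Its product with~$v^*\theta_r$ is as required.
\end{proof}

\begin{lemma}\label{lem:indicator}
Let~$P$ be flexible and~$r\ge2$. Let~$D$ be a compact open subset of~$\cX_r$ that is invariant under conjugation and disjoint from~$\cX_{r-1}$. There is a negligible element whose marks on~$\cX_r$ are given by~$p^{r+2}1_D$.
\end{lemma}

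\begin{proof}
Let~$K\in D$. Choose an open normal subgroup~$O\le P$ such that~$O\cap K$ lies in the Frattini subgroup of~$K$. Then the Frattini quotient of~$K$ extends to a homomorphism~$v\colon KO\to V_r$ that is trivial on~$O$. By compactness, there is an open normal subgroup~$O'\le O$ of~$P$ with~$N_P(KO')\le N_P(K)O$. Finitely many of the neighbourhoods~$\{K':K'O'=KO'\}$ cover~$D$. Choose a finite quotient~$G$ whose kernel lies in all the corresponding~$O'$ and which decides membership in~$D$. Let~$G'$ be as in Definition~\ref{def:flexible}, for the rank~$r$.

Let~$L\le G'$ be the image of a member of~$D$, which lies in the neighbourhood of~$K$, say. The preimage of~$N_{G'}(L)$ normalizes~$KO'$, and so it lies in~$N_P(K)O$. Let~$N$ be the intersection of~$N_{G'}(L)$ with the image of~$KO$. Its index in~$N_{G'}(L)$ is at most~$[N_P(K):K]<r$, and therefore divides~$p^r$. The group~$N$ contains~$L$, the homomorphism~$v$ is defined on it, and~$v(L)=V_r$.

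Factor~$P_N\to N$ through a free group~$F$ of finite rank. The element of Lemma~\ref{lem:bump} lies in~$\J_1(F)$. Restricting it to~$P_N$ and transferring it to~$P$, we get a negligible element. Its mark on~$\cX_r$ is~$p^2[N_{G'}(L):N]$ at the subgroups whose image is conjugate to~$L$, and zero at the others. Multiply by the appropriate power of~$p$, and sum over the conjugacy classes of the groups~$L$.
\end{proof}

\begin{proposition}\label{prop:soft}
If~$P$ is flexible and~$m\ge1$, then every element of~$\J_1(P)$ is the sum of an element of~$\J_m(P)$ and a negligible element.
\end{proposition}

\begin{proof}
Assume~$m\ge2$, and put~$q_0=p^{m+2}$. For~$r=1,\dots,m$, we modify the given element by negligible ones to get~$y_r\in\J_r(P)$ whose marks on~$\cX_m$ are divisible by~$q_0^{m-r}$. Proposition~\ref{prop:congruence} provides~$y_1$. Given~$y_{r-1}$, its marks on~$\cX_r$ are~$q_0^{m-r}$ times an integral combination of functions~$p^{r+2}1_D$ as in Lemma~\ref{lem:indicator}. So we can take~$y_r=y_{r-1}-q_0^{m-r}n$ with~$n$ negligible.
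\end{proof}

\subsection{The main results}

\begin{theorem}\label{thm:collapse}
At every prime, for every finite spectrum~$X$, we have
\[
\R_1(X)=\R_2(X)=\R_3(X)=\cdots.
\]
For every~$m$, an element of~$\R_1(X)$ can even be factored through an element~$z\in\J_m(G)$ that restricts to zero on all abelian subgroups of the~$p$-group~$G$.
\end{theorem}

\begin{proof}
Let~$f=\alpha(y)g$, with~$y\in\J_1(H)$ and~$g\colon X\to\Sigma^\infty\B H$. As~$g$ has finite order, it extends over the smash product of~$X$ with a mod~$p^b$ Moore spectrum. We may therefore assume that the identity of~$X$ has finite order. By Theorem~\ref{thm:cover}, the map~$g$ lifts to~$\tilde g\in\{X,\B P\}$ with~$P$ flexible. By Proposition~\ref{prop:soft}, the pullback of~$y$ to~$P$ is~$z+n$, with~$z\in\J_m(P)$ and~$n$ negligible. Proposition~\ref{prop:negligible} gives~$f=\alpha(z)\tilde g$. The element~$z$ comes from a finite quotient~$G_0$ of~$P$, and it lies in~$\J_m(G_0)$ because generators can be lifted.

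Two commuting elements of~$P$ generate a free abelian group that is also free, and hence cyclic. By compactness, there is a finite quotient~$P\to G\to G_0$ in which every commuting pair generates a subgroup with cyclic image in~$G_0$. Then all abelian subgroups of~$G$ have cyclic image in~$G_0$, and~$z$ restricts to zero on them.
\end{proof}

\begin{theorem}\label{thm:main}
Let~$X$ be a connected pointed finite complex, and let~$m\ge1$. At every prime,~$\R_m(\Sigma^\infty X)$ is independent of~$m$ and contains the kernel of
\[
[\,\Sigma^\infty X,\SS\,]\longrightarrow[\,\Sigma^\infty X,\L_1\SS\,].
\]
At odd primes, it equals this kernel, and it consists of the maps that factor through~$\alpha(\delta)\colon\Sip\B\He\to\SS$.
\end{theorem}

\begin{proof}
Combine Theorems~\ref{thm:first},~\ref{thm:KP}, and~\ref{thm:collapse}.
\end{proof}

\section{Examples and consequences}\label{sec:examples}

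We begin with the geometric meaning of Theorem~\ref{thm:main} for spheres.

\begin{example}
Call two finite coverings~$M_1$ and~$M_2$ of a closed manifold~$M$ {\it$m$-equivalent} if every map to~$M$ from a connected finite graph with first Betti number at most~$m$ has as many lifts to~$M_1$ as to~$M_2$. On each component, this says that their difference lies in the ideal~$\J_m$ of the joint monodromy group. A framing of~$M$ induces framings of its coverings, and the Segal map sends the class of~$M\to\B G$ to the class of the associated covering.

Now let~$p$ be odd,~$k>0$, and~$m\ge1$. The kernel of~$\pi_k\SS\to\pi_k\L_1\SS$ is the kernel of the Adams~$e$-invariant. Hence a~$p$-primary framed bordism class of dimension~$k$ is a difference~$[M_1]-[M_2]$ of~$m$-equivalent coverings of a framed manifold if and only if its~$e$-invariant vanishes.
\end{example}

\begin{example}\label{ex:Kn}
Let~$n\ge2$, and put~$N=p^n-1$. In the ring
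\[
\K(n)^*(\B V_2)=\K(n)^*[x,y]/(x^{N+1},y^{N+1}),
\]
the orbit~$[V_2/\ker\chi]$ of a non-trivial character with Euler class~$e$ maps to~$[p](e)/e=v_ne^N$. The free orbit is a product of two such orbits. The image of~$\theta_2$ therefore has the lowest term
\[
-v_n\Big(y^N+\sum_{t\in\FF_p}(x+ty)^N\Big).
\]
Since~$N>p-1$, the coefficient of~$x^{N-p+1}y^{p-1}$ is~$\binom{N}{p-1}v_n=v_n$. So~$\theta_2$ is non-zero in~$\K(n)^0(\B V_2)$, and hence on some finite skeleton.
\end{example}

The next result resembles Mitchell's theorem~\cite{Mitchell} that algebraic K-theory spectra of rings are~$\K(n)$-acyclic for~$n\ge2$.

\begin{theorem}\label{thm:ring}
Let~$R$ be a ring spectrum. Suppose that there is an~$m\ge1$ such that~$\J_m(G)$ maps to zero in~$R^0(\B G)$ for all finite~$p$-groups~$G$. Then the unit of~$R$ annihilates the cokernel of~$\J$ of every connected finite complex, and~$\K(n)_*R=0$ for all~$n\ge2$.
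\end{theorem}

\begin{proof}
The first claim is immediate from Theorem~\ref{thm:main}. By Theorem~\ref{thm:collapse}, the unit also annihilates the restriction of~$\alpha(\theta_2)$ to each finite skeleton of~$\B V_2$. If the ring spectrum~$\K(n)\wedge R$ were non-zero, the module map~$\K(n)\to\K(n)\wedge R$ would be non-zero, and hence split injective. This contradicts Example~\ref{ex:Kn}.
\end{proof}

\begin{corollary}
Let~$m\ge1$ be arbitrary. The inclusion~$\J_m(G)\subseteq\I_{n,p}(G)$ holds for all finite groups~$G$ if and only if~$n=0$, or~$n=1$ and~$p$ is odd.
\end{corollary}

\begin{proof}
The positive cases are due to Szymik~\cite[Theorems~3.7 and~4.4]{Szymik}. For~$n\ge2$, apply Theorem~\ref{thm:ring} to~$\L_n\SS$. For~$p=2$, he shows in~\cite[Example~5.1]{Szymik} that~$-\theta_2$ gives a map~$\B V_2\to\Omega^\infty\L_1\SS$ that is non-trivial in homology. It is therefore essential on a finite skeleton, and Theorem~\ref{thm:collapse} applies.
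\end{proof}

\begin{example}
Multiples and powers of the Ravenel ideals fare no better. Let~$\E_n$ be Morava E-theory, with~$n\ge2$, and let~$j\ge0$ and~$k\ge1$. The generalized character of~$p^j\theta_2^k$ takes the value~$p^{j+k}$ on a surjection~$\ZZ_p^n\to V_2$, see~\cite[Example~6.16]{HKR}. So this class is non-zero in~$\E_n^0(X)$ for some finite skeleton~$X$ of~$\B V_2$. Factor the restriction of~$\alpha(\theta_2)$ to~$X$ through~$z\in\J_m(G)$. The~$k$-th external power of~$z$ lies in~$\J_m(G^k)^k$. Its multiple by~$p^j$ pulls back to~$p^j\theta_2^k$ on the diagonal of~$X^k$. It follows that~$p^j\J_m(G^k)^k$ is not contained in~$\I_{n,p}(G^k)$.
\end{example}

\begin{remark}
Two questions are left open here. At the prime~$2$, we have not computed the common value of the~$\R_m(\Sigma^\infty X)$. It contains the cokernel of~J, in general properly by Szymik's example. It is contained in the kernel of the map to the algebraic K-theory of~$\QQ$, because sets with equal characters have isomorphic rational permutation modules. Also, for~$n\ge2$ we do not know whether every map~$\Sigma^\infty X\to\SS$ that is null in~$\L_n\SS$ factors through an element of some~$\I_{n,p}(G)$. This is the Kahn--Priddy theorem for~$n=0$, and Theorem~\ref{thm:KP} for~$n=1$ at odd primes.
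\end{remark}

\end{document}
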